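# Unentangled Proofs Do Not Help to Test Randomness or Entanglement of Quantum States

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies testers that receive copies of an unknown quantum state together with untrusted, unentangled quantum proofs, as in the class QMA(2). It shows that approximate state designs fool all such testers, provided the order of the design is a sufficiently large polynomial in the number of copies and qubits involved. It also shows that the proofs can be traded for polynomially many copies in two settings: testing any set of states against a Haar-random state, and testing any property of bipartite pure-state entanglement. These conclusions were previously available for a single proof. The results give exponential lower bounds for certifying support size, exclude low-degree tests assisted by unentangled provers, and yield a unitary oracle relative to which QSZK is not contained in QMA(2).

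## 1 Introduction

We study whether unentangled quantum proofs reduce the number of copies needed to test a property of an unknown quantum state. Such proofs define the class QMA(2) of Kobayashi, Matsumoto, and Yamakami [2003], whose position between QMA and NEXP remains unknown.

For a single proof the question is settled. Building on Aaronson [2006] and Harrow, Lin, and Montanaro [2017], Jeronimo, Magrafta, Slote, and Wu [2024] show that one proof can always be replaced by polynomially many copies. They also show that proofs promised to be subset states give an exponential saving for testing support size. Unentangled proofs lie between these two models. A related promise, nonnegativity of the amplitudes, raises QMA(2) to NEXP [Jeronimo and Wu, 2023].

The existing lower-bound methods do not decide this intermediate case. The single-proof arguments, including the bound of She and Yuen [2023] for entanglement entropy, amplify the verifier and then search for or guess its witness. Bostanci et al. [2026] exhibit an oracle problem that is hard for QMA by such an argument and yet easy for QMA(2). The bounds of Weggemans [2024] do apply to QMA(2), but they rest on yes- and no-instances that are close in norm. Finally, the disentangler of Jeronimo, Wu, and Xu [2026] converts two proofs into one of exponentially greater length. For an input on $m$ qubits, this route only excludes unentangled proofs of $O(m)$ qubits. Our results exclude proofs of $2^{\Omega(m)}$ qubits.

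Our strategy is to move the input by many small random reflections, and to follow an optimal proof along the way. Three observations make this possible. *First*, the optimality conditions of the proof give an explicit lower bound on the effect of one reflection. The corrected proof is still a legitimate unentangled proof. *Second*, this lower bound is almost nonnegative on average, by an integration-by-parts formula that only requires the copies of the input to have nearly maximal entropy. *Third*, reflections preserve this entropy and are their own inverses, so the one-sided bound gives a two-sided conclusion.

Our first result (Theorem 1) shows that every prior of nearly maximal entropy gives a verifier almost the same optimal acceptance probability as the Haar measure.

Our second result (Theorem 2) uses a least-favorable prior to construct a test with no proofs. This test detects every state on which the verifier departs from its Haar value. In particular, approximate designs fool unentangled proofs.

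Our third result (Theorem 3) removes the proofs from every testing problem that is invariant under local unitaries. This covers all properties of bipartite pure-state entanglement and all properties of the spectrum of a mixed state. We do not prove that proofs can be removed for arbitrary properties.

**Applications.** The support-size problem of Jeronimo et al. [2024] remains exponentially hard with unentangled proofs, so unentanglement cannot substitute for their promise. The impossibility of low-degree tests, proved by Alrabiah, Arunachalam, Grewal, and Wright [2026] for testers without proofs, extends to unentangled provers. Theorem 4 separates QSZK from QMA(2) by a unitary oracle. The corresponding separation from QMA holds with a classical oracle [Aaronson, 2012].

Section 2 defines the testing problem. Section 3 states the main results, and Section 4 gives the applications. The proofs are collected in the appendices.

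## 2 Testing with unentangled proofs

The input is a unit vector $\tau\in\mathbb C^d$, and $[\tau]:=|\tau\rangle\langle\tau|$. We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and $H$ for von Neumann entropy. Logarithms are natural. The letter $C$ denotes a universal constant that may change between statements. The integer $n$ always exceeds a sufficiently large universal constant.

### 2.1 The value of a verifier

An *unentangled tester of size $n$* receives at most $n$ copies of $\tau$ and any number of mutually unentangled proofs, with at most $n$ proof qubits in total. It may apply any two-outcome measurement. Its *value* at $\tau$ is the largest acceptance probability over the proofs. It solves a promise problem with *gap* $\delta$ if its value on every yes-instance exceeds its value on every no-instance by at least $\delta$.

It is convenient to work with a more general object.

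**Definition 1 (Verifier).** A verifier of size $n$ is an operator $0\preceq M\preceq I$ on $(\mathbb C^d)^{\otimes t}\otimes(\mathbb C^D)^{\otimes t}$, where $t\le n$ and $\log D\le n$. Its value is
$$h(\tau):=\max_{\|\psi\|=1}\ \langle \tau^{\otimes t}\otimes\psi^{\otimes t},\,M\,(\tau^{\otimes t}\otimes\psi^{\otimes t})\rangle .$$
We write $\bar h$ for the mean of $h$ under the Haar measure.

Every unentangled tester has the same value as a verifier of the same size. To see this, let $\psi$ be a state of all the proof registers, and take the $j$-th proof from the $j$-th copy of $\psi$. The resulting proofs are unentangled, and every product of pure proofs arises in this way. Note also that
$$|h(\tau)-h(\tau')|\le t\,\|\tau-\tau'\|. \tag{1}$$

### 2.2 Priors of nearly maximal entropy

For a prior $\mu$ on unit vectors, let $\rho_K(\mu):=\mathbb E_\mu[\tau]^{\otimes K}$. This state is supported on the symmetric subspace, which has dimension $d_K:=\binom{d+K-1}{K}$. The Haar measure gives the maximally mixed state $\pi_K$ on that subspace. We call $\mu$ a *$\xi$-approximate design of order $K$* if $\rho_K(\mu)$ is within trace distance $\xi$ of $\pi_K$.

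**Definition 2 (Entropy deficit).** The deficit of $\mu$ at order $K$ is
$$\Delta_K(\mu):=\log d_K-H(\rho_K(\mu)).$$

Applying a fixed unitary to $\tau$ leaves the deficit unchanged. The next lemma provides the priors that we use to study entanglement. For a probability vector $p\in\mathbb R^b$, let $\nu_p$ be the law of $(U\otimes V)\sum_i\sqrt{p_i}\,|ii\rangle$, where $U$ and $V$ are independent Haar unitaries.

**Lemma 1 (Spread-out Schmidt coefficients).** *If $\max_i p_i\le 1/(6K^2)$, then $\Delta_K(\nu_p)\le1$.*

*Proof.* See Appendix A.1. ∎

## 3 Main Results

### 3.1 The value under a prior with small deficit

The central estimate concerns a single random reflection.

**Lemma 2 (One reflection).** *Fix a verifier of size $n$ and $\varepsilon\in(0,1)$. Suppose that $(n/\varepsilon)^C\le K\le d$ and $\Delta_K(\mu)\le n$. Let $P$ be a projector of rank at least $\varepsilon d$. Let $u$ be a uniform unit vector in its range, independent of $\tau\sim\mu$. Then*
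$$\mathbb E\,h\big((I-2[u])\tau\big)\ \ge\ \mathbb E\,h(\tau)-\frac{\varepsilon}{d}.$$

*Proof.* See Appendix A.2. ∎

The Lipschitz bound (1) would allow a loss of order $d^{-1/2}$ per reflection. The loss in Lemma 2 is small enough to be summed over $d$ reflections.

**Theorem 1 (Small deficit fools unentangled proofs).** *Fix a verifier of size $n$. If $n^C\le K\le d$ and $\Delta_K(\mu)\le n$, then*
$$|\mathbb E_\mu h-\bar h|\le 1/n .$$

*Proof.* See Appendix A.3. ∎

Both inequalities in Theorem 1 are useful. One says that provers cannot certify the special structure of states drawn from $\mu$. The other says that they cannot certify its absence.

### 3.2 Removing the proofs

Consider the states whose value is noticeably above $\bar h$. By Theorem 1, every prior on this set has a large deficit. This includes the least-favorable prior, whose copies most resemble those of a Haar state. Its optimality condition gives one test that works at every point of the set.

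**Theorem 2 (Testing against the Haar measure).** *Fix a verifier of size $n$, and suppose that $n^C\le d\le e^n$. There is a test, using at most $n^C$ copies and no proof, that*

1. *accepts every $\tau$ with $|h(\tau)-\bar h|\ge 2/n$ with probability at least $1-e^{-n}$;*
2. *accepts a Haar-random state with probability at most $e^{-n/4}$.*

*Consequently, every $\xi$-approximate design $\mu$ of order $n^C$ satisfies*
$$\mu\big(|h-\bar h|\ge 2/n\big)\le \xi+2e^{-n/4}.$$

*Proof.* See Appendix A.4. ∎

The next result does not require either hypothesis to contain Haar-random states.

**Theorem 3 (Properties of entanglement).** *Consider a promise problem on unit vectors of $\mathbb C^a\otimes\mathbb C^a$, with $\log a\le n$, whose yes- and no-sets are invariant under local unitaries. If an unentangled tester of size $n$ solves it with gap $1/n$, then a tester without proofs solves it with bounded error from $n^C$ copies of the reduced state.*

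*Proof.* See Appendix A.5. ∎

A tester for a mixed state can be viewed as a tester for its purification. Theorem 3 therefore also applies to every unitarily invariant property of mixed states.

## 4 Applications

Theorem 2 gives a general lower-bound method. Suppose that the yes- and no-sets each support a $\frac12$-approximate design of order $L\le d$. If $\log d\le n$ and $n^C\le L$, each set contains a state whose value is within $2/n$ of $\bar h$. A tester of size $n$ with constant gap must therefore satisfy
$$\max\{n,\log d\}\ge L^{\Omega(1)}. \tag{2}$$

### 4.1 Support size

A subset state is a uniform superposition over a subset of the computational basis. Theorem 1.3 of Jeronimo et al. [2024] shows that a random subset state of size $s$ is a design of order $L$ with error $O(L^2/d+L/\sqrt s+sL/d)$. Taking $L=\lfloor d^{1/32}\rfloor$ in (2) gives the following result.

**Corollary 1.** *An unentangled tester that distinguishes $m$-qubit subset states of sizes $2^{m/8}$ and $2^{m/4}$ with constant gap has size $2^{\Omega(m)}$. This holds whichever size is the yes-case.*

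### 4.2 Low-degree tests

Let $q$ be prime. A phase state of degree $r$ has the form $q^{-m/2}\sum_{x\in\mathbb F_q^m}e^{2\pi i f(x)/q}|x\rangle$ with $\deg f\le r$. Put $L:=\binom{\lfloor m/2\rfloor}{\lfloor (r-1)/2\rfloor}$, and assume that $L=2^{o(m)}$. Alrabiah et al. [2026, Section 1.2] show that these states form a $2^{-\Omega(m)}$-approximate design of order $\Omega(L)$.

The squared overlap of $\tau$ with any phase state is at most $\|\tau\|_1^2/d$. Under the Haar measure this quantity converges in probability to $\pi/4<4/5$. Thus (2) applies.

**Corollary 2.** *Suppose that an unentangled tester of size $n\ge m\log q$ distinguishes, with constant gap, phase states of degree $r$ from states whose squared overlap with all of them is at most $4/5$. Then $n\ge L^{\Omega(1)}$.*

### 4.3 Statistical zero knowledge

We use the honest-verifier definition of QSZK given by Watrous [2002]. Controlled and inverse oracle queries are allowed.

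**Theorem 4.** *There are a unitary oracle $\mathcal O$ and a language in $\mathrm{QSZK}^{\mathcal O}$ such that neither the language nor its complement belongs to $\mathrm{QMA}(2)^{\mathcal O}$.*

*Proof.* See Appendix A.6. ∎

## 5 Conclusion

We showed that unentangled proofs give at most a polynomial saving in copies when a state is tested against the Haar measure, or when the property concerns bipartite pure-state entanglement. The argument uses the local optimality of the proof and a bound on its entropy.

Three questions remain. First, we do not know whether proofs can be removed for every property. Our reflections preserve closeness to the Haar measure, and we have no substitute for them under a general prior. Second, the oracle in Theorem 4 can be simulated with copies of a state, which is not true of a general classical oracle. Third, we have not optimized the polynomials, and the test in Theorem 2 need not be computationally efficient.

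## Appendix A. Proofs of Main Results

### A.1 Proof of Lemma 1

Put $p_*:=\max_i p_i\ge1/b$. We use standard facts about Schur functions $s_\lambda$ [Macdonald, 1995]. Under $U(b)\times U(b)$, the $K$-th symmetric power of $\mathbb C^b\otimes\mathbb C^b$ splits into inequivalent irreducible blocks, indexed by partitions $\lambda$ of $K$. Block $\lambda$ has dimension $s_\lambda(1^b)^2$. The state $\rho_K(\nu_p)$ is scalar on this block and gives it weight $f_\lambda s_\lambda(p)$, where $f_\lambda$ is the dimension of the corresponding representation of the symmetric group.

The character expansion, together with $\sum_i p_i^j\le p_*^{j-1}$, gives
$$s_\lambda(p)\le\frac{f_\lambda}{K!}\sum_{\sigma\in S_K}p_*^{K-\mathrm{cyc}(\sigma)}=\frac{f_\lambda}{K!}\prod_{j<K}(1+jp_*).$$
The hook-content formula gives $s_\lambda(1^b)\ge f_\lambda(b-K)^K/K!$. Hence
$$\|\rho_K(\nu_p)\|\le K!\,e^{K^2p_*/2}(b-K)^{-2K}.$$
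Since $d_K\le(b^2+K)^K/K!$ and $K/b\le1/2$,
$$\Delta_K(\nu_p)\le\log\big(d_K\|\rho_K(\nu_p)\|\big)\le K^2\Big(\frac{p_*}2+\frac1{b^2}+\frac4b\Big)\le 6K^2p_*\le1. \qquad ∎$$

### A.2 Proof of Lemma 2

**Notation and optimality conditions.** Let $\Pi$ project onto the vectors that are symmetric separately in the input registers and in the proof registers. We may assume that $M=\Pi M\Pi$. For unit vectors $\tau,\psi$, define
$$Z:=\tau^{\otimes t}\otimes\psi^{\otimes t},\qquad F:=\langle Z,MZ\rangle,\qquad N:=M-F\,\Pi,$$
$$J_1v:=t\,\Pi(v\otimes\tau^{\otimes(t-1)}\otimes\psi^{\otimes t}),\qquad J_2w:=t\,\Pi(\tau^{\otimes t}\otimes w\otimes\psi^{\otimes(t-1)}).$$
Thus $J_1,J_2$ are the derivatives of $Z$ in $\tau,\psi$. Put
$$g_a:=J_a^\dagger NZ,\qquad A_{ab}:=J_a^\dagger NJ_b,\qquad B:=-A_{22}.$$
We have $\|N\|\le1$, $\|g_a\|\le t$ and $\|A_{ab}\|\le t^2$.

Choose a measurable maximizer $\psi=\psi(\tau)$, which is possible by compactness and continuity. The quadratic form of $N$ is nonpositive at $\tau^{\otimes t}\otimes(\psi+w)^{\otimes t}$ for every $w$, and vanishes at $w=0$. Its first-order term must vanish. Its second-order terms at $w$ and $iw$ are nonpositive and average to $\langle w,A_{22}w\rangle$. Therefore
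$$g_2=0,\qquad B\succeq0. \tag{3}$$

Set $\eta:=\varepsilon^2/8$ and $\lambda:=\eta^2/(400t^2n)$, and define
$$R:=(B+\lambda+i\lambda)^{-1},\qquad \Gamma:=\tfrac12(R+R^\dagger),\qquad S:=A_{11}+A_{12}\Gamma A_{21}. \tag{4}$$
By (3), $0\preceq\Gamma\preceq I/\lambda$ and $\Gamma B\Gamma\preceq\Gamma$.

**Correcting the proof.** Let $v:=-2\langle u,\tau\rangle u$, so that $\tau+v$ is the reflected input. We use the proof obtained by normalizing $\psi+w$, where $w:=\Gamma A_{21}v$. Put $s:=\|v\|+\|w\|$ and $L:=1+t^2/\lambda$, so that $s\le L\|v\|$.

Suppose first that $ts\le1/2$. Expanding in $(v,w)$,
$$Z':=(\tau+v)^{\otimes t}\otimes(\psi+w)^{\otimes t}=Z+Z_1+Z_2+O(t^3s^3),$$
where $Z_1=J_1v+J_2w$, the term $Z_2$ is quadratic, and $\|Z_j\|\le(ts)^j$. Moreover $\|Z'\|^{-2}=1+O(ts)$ and
$$\langle Z_1,NZ_1\rangle=\big\langle v,\big(A_{11}+A_{12}(2\Gamma-\Gamma B\Gamma)A_{21}\big)v\big\rangle\ge\langle v,Sv\rangle .$$
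Since $h(\tau+v)-h(\tau)\ge\langle Z',NZ'\rangle/\|Z'\|^2$, we obtain
$$h(\tau+v)-h(\tau)\ge 2\operatorname{Re}\langle g_1,v\rangle+\langle v,Sv\rangle+2\operatorname{Re}\mathcal Q(v)-C\big(t^3s^3+ts\,|\langle g_1,v\rangle|\big). \tag{5}$$
Here $\mathcal Q(v):=\langle Z,NZ_2\rangle$ is a holomorphic quadratic form with $|\mathcal Q(v)|\le t^2s^2$. After increasing $C$, (5) also holds when $ts>1/2$. In that case the left side is at least $-1$, and the first three terms on the right sum to at most $2ts+3t^2s^2$.

**Averaging.** Let $r:=\operatorname{rank}P$. We have $\mathbb E[u]=P/r$ and
$$\mathbb E[u]^{\otimes2}=\frac{(I+\mathrm{SWAP})P^{\otimes2}}{r(r+1)}.$$
Consequently,
$$\mathbb E_uv=-\frac{2P\tau}r,\qquad \mathbb E_u\,vv^\dagger=\frac{4(\|P\tau\|^2P+P[\tau]P)}{r(r+1)},\qquad \mathbb E_u\mathcal Q(v)=\frac{8\mathcal Q(P\tau)}{r(r+1)}.$$
The same formula gives $\mathbb E_u\|v\|^4\le C/r^2$ and $\mathbb E_u|\langle g_1,v\rangle|^2\le Ct^2/r^2$. Substituting in (5), and using $\|S\|\le t^2L$, yields
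$$\mathbb E_uh(\tau+v)-h(\tau)\ge\frac4r\left(\frac{\operatorname{Tr}PS}{d}-\operatorname{Re}\langle\tau,Pg_1\rangle-t^2L\Big|\|P\tau\|^2-\frac rd\Big|-\frac{Ct^3L^3}{\sqrt r}\right).$$

Now average over $\tau$. By Lemma 6 in Appendix B, the first two terms in parentheses have total mean at least $-\eta$. The quantity $L$ is polynomially bounded in $n/\varepsilon$, and $r\ge\varepsilon K$. Hence the second part of Lemma 6 shows that the last two terms also have total mean at least $-\eta$ once $K\ge(n/\varepsilon)^C$. The loss is at most $8\eta/r\le\varepsilon/d$. ∎

### A.3 Proof of Theorem 1

For a unitary $U$, let $\Phi(U):=\mathbb E_\mu h(U\tau)$. Put $\varepsilon:=n^{-5}$. Fix $U$ and a projector $P$ of rank $\lfloor d/2\rfloor$. Draw a uniformly random orthonormal basis $u_1,u_2,\dots$ of the range of $P$, and define
$$P_j:=P-\sum_{i\le j}[u_i],\qquad U_j:=\Big(I-2\sum_{i\le j}[u_i]\Big)U .$$

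Given $u_1,\dots,u_j$, the law of $U_j\tau$ has the same deficit as $\mu$. Also, $u_{j+1}$ is uniform in the range of $P_j$, and $U_{j+1}=(I-2[u_{j+1}])U_j$. While $\operatorname{rank}P_j\ge\varepsilon d$, Lemma 2 therefore gives
$$\mathbb E\Phi(U_{j+1})\ge\mathbb E\Phi(U_j)-\varepsilon/d.$$

Stop at the first $j$ with $\operatorname{rank}P_j<\varepsilon d$. The total loss is at most $\varepsilon$. The vectors $U_j\tau$ and $(I-2P)U\tau$ differ by $2P_jU\tau$. Since $P_j$ is a uniformly random subprojector of $P$, we have $\mathbb E\|P_jU\tau\|^2\le3\varepsilon$. By (1),
$$\Phi((I-2P)U)\ge\Phi(U)-\varepsilon-4t\sqrt\varepsilon .$$
Applying this with $U=I$ and with $U=I-2P$ gives
$$|\Phi(I-2P)-\Phi(I)|\le\varepsilon+4t\sqrt\varepsilon. \tag{6}$$

Finally, let $P$ be uniformly random. For fixed $\tau$, the vector $(I-2P)\tau$ has the form $\alpha\tau+\sqrt{1-|\alpha|^2}\,\xi$, where $\xi$ is a uniform unit vector in $\tau^\perp$. Here $\alpha=1-2\|P\tau\|^2$, so $\mathbb E|\alpha|^2=O(1/d)$. A Haar vector has the same form with $\mathbb E|\alpha|^2=1/d$. Both vectors are within mean distance $O(d^{-1/2})$ of their respective $\xi$. Thus (1) gives
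$$|\mathbb E_P\Phi(I-2P)-\bar h|\le Ct/\sqrt d.$$
Together with (6), this proves the theorem. ∎

### A.4 Proof of Theorem 2

Let $K$ be the least order allowed in Theorem 1, and let $Y:=\{\tau:h(\tau)\ge\bar h+2/n\}$. This set is compact, and we may assume that it is nonempty. Choose a prior $\mu^*$ on $Y$ that maximizes the entropy of $\sigma:=(\rho^*+\pi_K)/2$, where $\rho^*:=\rho_K(\mu^*)$. Theorem 1 gives $\Delta_K(\mu^*)>n$.

We use the optimality argument for capacity-achieving ensembles [Schumacher and Westmoreland, 2001]. Work on the symmetric subspace, where $\sigma$ is invertible. Differentiating toward the point mass at any $\tau\in Y$ gives
$$-\operatorname{Tr}[\tau]^{\otimes K}\log\sigma\le-\operatorname{Tr}\rho^*\log\sigma\le H(\rho^*)+\log2 .$$
Thus $X:=\log(d_K\sigma)$ has mean at least $n-1$ in the state $\tau^{\otimes K}$. Its eigenvalues are at most $\log d_K\le Kn$.

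Let $Q$ be the spectral projector of $X$ for $[n/2,\infty)$. For all $\tau\in Y$,
$$\operatorname{Tr}Q[\tau]^{\otimes K}\ge\frac{n/2-1}{Kn}\ge\frac1{4K},\qquad \operatorname{Tr}Q\pi_K\le e^{-n/2}\operatorname{Tr}Q\sigma\le e^{-n/2}.$$

Construct a second projector in the same way for $\{h\le\bar h-2/n\}$. Measure each projector on $4Kn$ fresh blocks of $K$ copies, and accept if any measurement accepts. The test uses $8K^2n$ copies. It rejects a state in either set with probability at most $e^{-n}$. By a union bound, it accepts a Haar state with probability at most $8Kne^{-n/2}\le e^{-n/4}$.

Under a $\xi$-approximate design of order $8K^2n$, the test accepts with probability at most $\xi+e^{-n/4}$. This gives the last assertion. ∎

### A.5 Proof of Theorem 3

Let $K$ be the least order allowed in Lemma 7 of Appendix B when $n$ is replaced by $8n$. Put $\gamma:=1/(64n^4)$ and $r:=\lceil6K^2/\gamma\rceil$. Let $p$ and $q$ be the decreasing spectra of the reduced states of a yes-instance and a no-instance, padded with zeros. We claim that
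$$\sum_{i\le r}|p_i-q_i|>\gamma. \tag{7}$$

Suppose otherwise. Put $\phi_p:=\sum_{i\le r}\sqrt{p_i}\,|ii\rangle$ and $w_p:=\sum_{i>r}p_i$, and define $\phi_q,w_q$ likewise. Then
$$\|\phi_p-\phi_q\|^2\le\gamma,\qquad (\sqrt{w_p}-\sqrt{w_q})^2\le|w_p-w_q|\le\gamma.$$

If $\min\{w_p,w_q\}\le\gamma$, the states $\sum_i\sqrt{p_i}\,|ii\rangle$ and $\sum_i\sqrt{q_i}\,|ii\rangle$ are within distance $4\sqrt\gamma$. By (1), their values differ by at most $1/(2n)$. This contradicts the gap.

Otherwise, let $p'$ and $q'$ be the normalized tails. Their entries are at most $1/(r\gamma)\le1/(6K^2)$. By Lemma 1, both $\nu_{p'}$ and $\nu_{q'}$ have deficit at most one on the tail space $\mathbb C^{a-r}\otimes\mathbb C^{a-r}$, whose dimension exceeds $K$. On that space, define
$$h^\sharp(\tau):=\max_\theta h(\phi_p+\sqrt{w_p}\,e^{i\theta}\tau).$$
Lemma 7 shows that the means of $h^\sharp$ under the two priors differ by at most $1/(4n)$.

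Under $\nu_{p'}$, every state in this maximum is a yes-instance. Under $\nu_{q'}$, every such state is within $\sqrt{2\gamma}$ of a no-instance. The means therefore differ by at least $1/n-n\sqrt{2\gamma}>3/(4n)$. This contradiction proves (7).

O'Donnell and Wright [2016] show that the largest $r$ eigenvalues of a state can be estimated to $\ell_1$ error $\gamma/2$, with bounded failure probability, from $O(r^2/\gamma^2)$ copies. By (7), this estimate decides the problem. ∎

### A.6 Proof of Theorem 4

For each even $m$, the oracle is specified by a state $\tau_m\in\mathbb C^{2^m}\otimes\mathbb C^{2^m}$ with equal nonzero Schmidt coefficients. Its Schmidt rank is either $2^{m/2}$ or $2^m$. The language consists of the strings $1^m$ for which the rank is $2^{m/2}$. Adjoin an orthogonal unit vector $|\bot\rangle$, and set
$$\phi_m:=(|\bot\rangle-\tau_m)/\sqrt2,\qquad \mathcal O_m:=I-2[\phi_m].$$
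One query maps $|\bot\rangle$ to $\tau_m$.

**Zero-knowledge protocol.** The verifier flips a private coin. Depending on the coin, it sends half of $\tau_m$ or half of a standard maximally entangled state. It accepts if the prover guesses the coin.

For full rank the two messages are identical, so soundness is $1/2$. For low rank the prover measures the projector onto the support of the reduced state of $\tau_m$, and errs with probability at most $2^{-m/2}$. A simulator that uses the coin as the answer has exponentially small error. Two repetitions reduce soundness to $1/4$.

**Lower bound.** Following Ji, Liu, and Song [2018], replace a query by $I-2\Pi_{\rm sym}$, acting on the query register and $\ell$ fresh copies of $\phi_m$. If $x\perp\phi_m$, then
$$\|\Pi_{\rm sym}(x\otimes\phi_m^{\otimes\ell})\|=\|x\|/\sqrt{\ell+1}.$$
Each query, controlled or not, is therefore simulated with error at most $2/\sqrt{\ell+1}$.

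Fix the oracle at all other lengths. A QMA(2) machine that is correct on $1^m$ for every choice of $\tau_m$ would give an unentangled tester for $\phi_m$ with polynomial size and constant gap. Both sets of admissible $\tau_m$ are invariant under phases. By Lemma 1, both support priors with deficit at most one at any fixed polynomial order, once $m$ is large. Lemma 7 rules out the gap, whichever set is accepted.

Now enumerate the QMA(2) oracle machines, once for the language and once for its complement. At each stage take a fresh, sufficiently large even $m$. Fix all other lengths that the machine can query on $1^m$, and then choose $\tau_m$ on which it fails. Complete the oracle with arbitrary admissible states. ∎

## Appendix B. Main Auxiliary Lemmas

In Sections B.1–B.4, $(\tau,\psi)$ is a random pair of unit vectors in $\mathbb C^d\times\mathbb C^D$ with $\tau\sim\mu$. We assume that
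$$2\le K\le d,\qquad \Delta_K(\mu)\le n,\qquad \log D\le n.$$
Write $Z_{j,k}:=\tau^{\otimes j}\otimes\psi^{\otimes k}$. Let $W$ be an independent Haar unitary on $\mathbb C^d$, and let $\widehat W:=W_1+\dots+W_j$ act on the input registers. We use the identities
$$\mathbb E\,W^\dagger XW=(\operatorname{Tr}X)I/d,\qquad \mathbb E\,W^\dagger\otimes W=\mathrm{SWAP}/d.$$

### B.1 A commutator bound

The first lemma bounds a version of the skew information of Wigner and Yanase [1963]. The bound does not grow with the number of input copies.

**Lemma 3.** *For $k\ge1$, put $\rho_j:=\mathbb E[Z_{j,k}]$, the mean of the projector onto $Z_{j,k}$. There is $j\in(K/2,K]$ such that*
$$\mathbb E_W\big\|\widehat W\sqrt{\rho_j}-\sqrt{\rho_j}\,\widehat W\big\|_2^2\le24kn .$$

*Proof.* Put $Y:=\sqrt{\rho_j}$, and let $G$ be its partial trace over the first input register. Since $Y$ is supported on vectors symmetric in the input registers,
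$$\mathbb E_W\operatorname{Tr}Y^2\widehat W^\dagger\widehat W=j+\frac{j(j-1)}d,$$
$$\mathbb E_W\operatorname{Tr}Y\widehat W^\dagger Y\widehat W=j^2\,\mathbb E_W\operatorname{Tr}YW_1^\dagger YW_1=\frac{j^2}d\|G\|_2^2 .$$
The operator $\widehat W$ is normal. With $q_j:=d_j/d_{j-1}=(d+j-1)/j$, it follows that
$$\mathbb E_W\|\widehat WY-Y\widehat W\|_2^2=\frac{2j(d+j-1)}d\Big(1-\frac{\|G\|_2^2}{q_j}\Big). \tag{8}$$

For a state $\rho$ and a positive operator $\sigma$, Jensen's inequality in their eigenbases gives
$$\operatorname{Tr}\rho(\log\sigma-\log\rho)\le2\log\operatorname{Tr}\sqrt\rho\sqrt\sigma.$$
Take $\rho=\rho_j$ and $\sigma=I\otimes\rho_{j-1}$. By Cauchy–Schwarz,
$$H(\rho_j)-H(\rho_{j-1})\le2\log\operatorname{Tr}G\sqrt{\rho_{j-1}}\le\log\|G\|_2^2 .$$
Since $1-x\le-\log x$, the nonnegative quantity (8) is at most $4K\epsilon_j$, where
$$\epsilon_j:=\log q_j-H(\rho_j)+H(\rho_{j-1})\ge0.$$
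Telescoping and applying the Araki–Lieb inequality gives
$$\sum_{j\le K}\epsilon_j=\log d_K-H(\rho_K)+H(\rho_0)\le\Delta_K(\mu)+2k\log D\le3kn .$$
Some $j\in(K/2,K]$ therefore has $\epsilon_j\le6kn/K$. ∎

### B.2 Second moments of symmetrized operators

The next bound is a form of the variance decomposition of Hoeffding [1948].

**Lemma 4.** *Fix $\tau,\psi$, and let $m\le k\le j$. Let $O$ act on $m$ input registers and $m$ proof registers. Let $\widehat O$ be its average over all ordered placements among $j$ input registers and $k$ proof registers. Define $y\in\psi^\perp$ by*
$$\langle w,y\rangle=\frac{d}{ds}\Big|_{s=0}\big\langle\tau^{\otimes m}\otimes(\psi+sw)^{\otimes m},OZ_{m,m}\big\rangle\qquad(w\perp\psi,\ s\in\mathbb R).$$
*Then*
$$\|\widehat OZ_{j,k}\|^2\le|\langle Z_{m,m},OZ_{m,m}\rangle|^2+\frac{\|y\|^2}k+\Big(\frac mj+\frac{m^2}{k^2}\Big)\|O\|^2 .$$

*Proof.* Let $\Pi$ symmetrize the two groups of registers. Then $\widehat OZ_{j,k}=\Pi\xi$, where $\xi:=(O\otimes I)Z_{j,k}$. Split each register into the span of its original vector and the orthogonal complement. Let $\xi_{ab}$ be the part of $\xi$ in which exactly $a$ input registers and $b$ proof registers lie in the complement. The vectors $\Pi\xi_{ab}$ are mutually orthogonal.

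By symmetry, $\Pi\xi_{ab}$ has equal mass on the $\binom ja\binom kb$ choices of these registers. The vector $\xi_{ab}$ is supported on $\binom ma\binom mb$ of them. Applying Cauchy–Schwarz to $\|\Pi\xi_{ab}\|^2=\langle\xi_{ab},\Pi\xi_{ab}\rangle$ gives
$$\|\Pi\xi_{ab}\|^2\le(m/j)^a(m/k)^b\|\xi_{ab}\|^2.$$
This bounds all terms with $a\ge1$ or $b\ge2$.

The term $\xi_{00}$ gives the squared mean. Finally, $\Pi\xi_{01}$ is the symmetrization of $Z_{j,k}$ with one copy of $\psi$ replaced by $y$. Its squared norm is $\|y\|^2/k$. ∎

### B.3 Integration by parts

We first define a class of polynomial maps. An operator-valued function of unit vectors $\tau,\psi$ has *degree at most $m$* and *weight at most $\Lambda$* if it can be written as
$$\big(\langle\tau^{\otimes a}\otimes\psi^{\otimes b}|\otimes I\big)\,T\,\big(|\tau^{\otimes a'}\otimes\psi^{\otimes b'}\rangle\otimes I\big),$$
where $a,b,a',b'\le m$ and $T$ is a fixed operator with $\|T\|\le\Lambda$. Its *type* is $(a'-a,b'-b)$. Vectors are included as operators with domain $\mathbb C$.

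Under products, degrees and types add, and weights multiply. Maps of the same type can be added after padding with factors $\langle\tau,\tau\rangle$ and $\langle\psi,\psi\rangle$. Their weights then add.

Let $\partial_1f$ and $\partial_2f$ denote the derivatives of $f$ in the kets $\tau$ and $\psi$, with the bras held fixed, composed on the right with $I-[\tau]$ and $I-[\psi]$ respectively. These derivatives satisfy the product rule and are unaffected by padding.

The following lemma is an approximate identity of the kind used by Stein [1972]. It allows $\psi$ to depend on $\tau$ in an arbitrary way.

**Lemma 5.** *Let $f$ take values in $\mathbb C^d$ and have type $(1,0)$, degree at most $m$, and weight at most $\Lambda$. If $K\ge2m^2$, then*
$$\Big|\mathbb E\Big(\langle\tau,f\rangle-\frac{\operatorname{Tr}\partial_1f}d\Big)\Big|\le5\sqrt n\,\Big(\frac{\mathbb E\|\partial_2f\|_2^2}d\Big)^{1/2}+\frac{C\sqrt n\,m\Lambda}{K^{1/4}} .$$

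*Proof.* After padding, write
$$f=(I\otimes\langle\tau^{\otimes(m-1)}\otimes\psi^{\otimes m}|)\,TZ_{m,m}.$$
Put $k:=\lfloor\sqrt{K/2}\rfloor$, and take $j$ from Lemma 3. Then $m\le k$ and $k^2\le j\le d$. Let $O:=W_1^\dagger T$, so that $\langle Z_{m,m},OZ_{m,m}\rangle=\langle W\tau,f\rangle$.

We compute the mean of $\widehat O\widehat W-\widehat W\widehat O$ in the state $Z_{j,k}$, averaged over $W$. Registers outside a placement of $O$ cancel. The term $O\sum_{s\le m}W_s$ gives $1/d$ times the trace of the full ket derivative of $f$ in $\tau$. By homogeneity, this is
$$\big(\operatorname{Tr}\partial_1f+m\langle\tau,f\rangle\big)/d.$$
The term $W_1O$ gives $\langle\tau,f\rangle$. Each $W_sO$ with $2\le s\le m$ gives $\langle\tau,f\rangle/d$. Therefore
$$\mathbb E_W\operatorname{Tr}\rho_j(\widehat O\widehat W-\widehat W\widehat O)=\mathbb E\Big(\frac{\operatorname{Tr}\partial_1f}d-\Big(1-\frac1d\Big)\langle\tau,f\rangle\Big). \tag{9}$$

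Put $Y:=\sqrt{\rho_j}$ and $E:=\widehat WY-Y\widehat W$. Since $\widehat W\rho_j-\rho_j\widehat W=EY+YE$, Cauchy–Schwarz and Lemma 3 bound the absolute value of (9) by
$$\sqrt{24kn}\,\Big((\mathbb E\|\widehat OZ_{j,k}\|^2)^{1/2}+(\mathbb E\|\widehat O^\dagger Z_{j,k}\|^2)^{1/2}\Big). \tag{10}$$

Apply Lemma 4 to $O$ and $O^\dagger$. In both cases the squared mean averages over $W$ to $\|f\|^2/d\le\Lambda^2/d$.

For $O$, the vector $y$ is a sum of $m$ vectors $(\langle W\tau|\otimes I)\zeta_s$. Each $\zeta_s\in\mathbb C^d\otimes\psi^\perp$ is independent of $W$ and has norm at most $\Lambda$. Hence $\mathbb E_W\|y\|^2\le m^2\Lambda^2/d$.

For $O^\dagger$, we have $y=(\partial_2f)^\dagger W\tau$, so $\mathbb E_W\|y\|^2=\|\partial_2f\|_2^2/d$. It follows that
$$\mathbb E\|\widehat OZ_{j,k}\|^2\le\frac{4m^2\Lambda^2}{k^2},\qquad \mathbb E\|\widehat O^\dagger Z_{j,k}\|^2\le\frac{\mathbb E\|\partial_2f\|_2^2}{dk}+\frac{4m^2\Lambda^2}{k^2}.$$
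Substitute these bounds in (10). The extra term $\langle\tau,f\rangle/d$ in (9) has absolute value at most $\Lambda/d$. ∎

### B.4 The mean effect of correcting the proof

**Lemma 6.** *In the setting of Appendix A.2, with $\psi=\psi(\tau)$ and $K\ge(n/\eta)^C$,*
$$\mathbb E\Big(\frac{\operatorname{Tr}PS}d-\operatorname{Re}\langle\tau,Pg_1\rangle\Big)\ge-\eta,\qquad \mathbb E\Big(\|P\tau\|^2-\frac rd\Big)^2\le\frac{C\sqrt n}{K^{1/4}} .$$

*Proof.* For the second inequality, take $f=(\|P\tau\|^2-r/d)P\tau$ in Lemma 5. This map has degree at most two and weight at most one. Also $\partial_2f=0$ and
$$\langle\tau,f\rangle-\operatorname{Tr}\partial_1f/d=(\|P\tau\|^2-r/d)^2+O(1/d).$$

For the first inequality, regard the objects of Appendix A.2 as functions of arbitrary unit vectors $\tau,\psi$. The map $N$ has degree at most $t$ and weight at most one, since it is obtained by contracting $I\otimes M-M\otimes\Pi$ with $Z$ in the first factor. Thus $g_a$ and $A_{ab}$ have degree $O(t)$, and weights at most $t$ and $t^2$ respectively.

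*Step 1: approximating the resolvent.* We can write
$$B=(\langle\Omega|\otimes I)\,\Theta\,(|\Omega\rangle\otimes I),\qquad \Omega:=\tau^{\otimes2t}\otimes\psi^{\otimes(2t-1)},$$
where $\Theta$ is a fixed Hermitian operator of norm at most $t^2$. Take $\ell$ blocks of the registers of $\Omega$. Let $\Theta_s$ apply $\Theta$ to block $s$ and to a common copy of $\mathbb C^D$. Define
$$\bar\Theta:=\frac1\ell\sum_s\Theta_s,\qquad V:=|\Omega\rangle^{\otimes\ell}\otimes I,\qquad \widetilde R:=V^\dagger(\bar\Theta+\lambda+i\lambda)^{-1}V .$$
The map $\widetilde R$ has type $(0,0)$, degree at most $2t\ell$, and weight at most $1/\lambda$.

In the range of $\Theta_sV-VB$, block $s$ is orthogonal to $\Omega$ and every other block equals $\Omega$. These ranges are mutually orthogonal, so $\|\bar\Theta V-VB\|\le t^2/\sqrt\ell$. The identity
$$\widetilde R-R=V^\dagger(\bar\Theta+\lambda+i\lambda)^{-1}(VB-\bar\Theta V)R$$
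then gives
$$\|\widetilde R-R\|\le\frac{t^2}{\lambda^2\sqrt\ell}. \tag{11}$$

*Step 2: the test function.* Define
$$f:=P(g_1+A_{12}\widetilde Rg_2).$$
It has type $(1,0)$, degree $O(t\ell)$, and weight at most $2t^3/\lambda$. With $Q_1:=I-[\tau]$ and $Q_2:=I-[\psi]$, direct differentiation gives
$$\partial_bg_a=A_{ab}Q_b-(J_a^\dagger Z)\,g_b^\dagger Q_b,\qquad\text{so}\qquad\|\partial_bg_a-A_{ab}\|_2\le2t^2 .$$

At $\psi=\psi(\tau)$ we have $g_2=0$, so the derivatives of $A_{12}\widetilde R$ do not contribute. Using $I-RB=(1+i)\lambda R$, we obtain
$$f=Pg_1,\qquad \partial_1f=P(A_{11}+A_{12}RA_{21})+E_1,\qquad \partial_2f=(1+i)\lambda PA_{12}R+E_2 .$$
An operator with range in $\mathbb C^d$ satisfies $\|X\|_2\le\sqrt d\,\|X\|$. Hence (11) gives
$$\frac{\|E_b\|_2}{\sqrt d}\le\kappa:=\frac{t^6}{\lambda^2\sqrt\ell}+\frac{4t^4}{\lambda\sqrt d},\qquad b=1,2.$$
In particular, $|\operatorname{Tr}E_1|/d\le\kappa$.

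*Step 3: applying Lemma 5.* Define
$$G:=\frac1d\,\mathbb E\operatorname{Tr}(PA_{12}\Gamma A_{21})\ge0,\qquad c:=\mathbb E\Big(\operatorname{Re}\langle\tau,Pg_1\rangle-\frac{\operatorname{Tr}PA_{11}}d\Big)\le2t^2 .$$
We must show that $c-G\le\eta$. This is immediate if $G>2t^2$, so assume that $G\le2t^2$.

Since $B\succeq0$, we have $\Gamma=(B+\lambda)RR^\dagger\succeq\lambda RR^\dagger$. Therefore
$$\big(\mathbb E\|\partial_2f\|_2^2/d\big)^{1/2}\le\sqrt{2\lambda G}+\kappa\le2t\sqrt\lambda+\kappa .$$
Taking real parts in Lemma 5 gives
$$c-G\le10t\sqrt{n\lambda}+6\sqrt n\,\kappa+\frac{C\sqrt n\,t^4\ell}{\lambda K^{1/4}} .$$
The first term equals $\eta/2$. Choose $\ell$ to be a sufficiently large fixed power of $\lceil n/\eta\rceil$, and then require $K$ to exceed a larger fixed power. Since $d\ge K$, the remaining terms sum to at most $\eta/2$, and the degree condition of Lemma 5 holds. ∎

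### B.5 Inputs with a fixed component

Theorems 3 and 4 concern inputs in which only one component is random. Copies of that component do not determine its phase relative to the rest, so we let the proof supply the phase.

**Lemma 7.** *Let $h$ be the value of an unentangled tester of size $n$ on $\mathbb C^{d'}$, where $\log d'\le n$. Identify $\mathbb C^d$ with a subspace of $\mathbb C^{d'}$. Fix $\phi_0\perp\mathbb C^d$ and $c>0$ with $\|\phi_0\|^2+c^2=1$, and put*
$$h^\sharp(\tau):=\max_\theta h(\phi_0+ce^{i\theta}\tau).$$
*If $n^C\le K\le d$ and $\Delta_K(\mu)\le n$, then the means of $h^\sharp$ under $\mu$ and under the Haar measure differ by at most $1/n$.*

*Proof.* We construct a verifier with input $\tau$. Its proof is a pure state of $\mathbb C^{d'}$ together with the original proof registers. Let $\sigma$ be the reduced state on $\mathbb C^{d'}$. Using separate copies of the new proof, run the original tester on copies of $\sigma$ and on the product of the reduced proof states. Call its acceptance probability $F_0$.

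Put $p:=\|\phi_0\|^2$ and $q:=c^2$, and define
$$\alpha:=\langle\phi_0,\sigma\phi_0\rangle,\qquad\beta:=c^2\langle\tau,\sigma\tau\rangle,\qquad\gamma:=c^2|\langle\phi_0,\sigma\tau\rangle|^2,$$
$$x:=(\alpha-p^2)^2+(\beta-q^2)^2+(\gamma-p^2q^2)^2 .$$
Each of $\alpha,\beta,\gamma$ is the trace of a product of copies of $\sigma$, $[\tau]$, and fixed contractions. Such a trace is the mean of a contraction involving a cyclic shift of the registers. Taking Hermitian parts, $x$ is the mean of an observable of norm $O(1)$ on $O(1)$ copies of the input and proof.

Let $\varepsilon:=1/(4n)$ and $\Lambda:=(2n/\varepsilon)^8$. Let $v(\tau)$ be the maximum of $F_0-\Lambda x$ over the new proof. The choice $\sigma=[\phi_0+ce^{i\theta}\tau]$ has $x=0$, so $v\ge h^\sharp$.

Conversely, a proof with $x\ge1/\Lambda$ has nonpositive payoff. If $x<1/\Lambda$, then
$$\max_\theta\operatorname{Tr}\sigma[\phi_0+ce^{i\theta}\tau]=\alpha+\beta+2\sqrt\gamma\ge1-4x^{1/4}.$$
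Thus $\sigma$ is within trace distance $2x^{1/8}\le\varepsilon/n$ of one of these states, and $F_0\le h^\sharp+\varepsilon$. We conclude that
$$h^\sharp\le v\le h^\sharp+\varepsilon.$$

For a sufficiently large constant $C$, the function $\frac12+v/(C\Lambda)$ is the value of a verifier of size $O(n)$. Apply Theorem 1 with a sufficiently large power of $n$ in place of $n$. The two means of $v$ then differ by at most $1/(2n)$, which proves the lemma. ∎
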